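# Pluriclosed flow on Fano manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the normalized pluriclosed flow on a Fano manifold, starting from an arbitrary pluriclosed metric in the first Chern class. The torsion potential decays exponentially and Perelman's estimates hold. If a Kähler–Einstein metric exists, the flow converges to one exponentially. If a Kähler–Ricci soliton exists, the flow converges to it modulo automorphisms. On every Fano manifold, the flow subconverges to a Kähler–Ricci soliton on a $\mathbb Q$-Fano variety. In particular, the convergence conjecture of Apostolov–Streets–Ustinovskiy for the generalized Kähler–Ricci flow holds, with no symmetry assumption.

## 0. Introduction

Let $X$ be a Fano manifold of dimension $n\ge2$. A Hermitian metric $\omega$ is *pluriclosed* if $\partial\bar\partial\omega=0$. We write $\omega\in2\pi c_1$ if its Aeppli class is $2\pi c_1(X)$. The *torsion potential* of $\omega$ is the unique $(2,0)$-form $\beta$ with $i\bar\partial\beta=\partial\omega$. It vanishes exactly when $\omega$ is Kähler. The normalized pluriclosed flow of Streets and Tian [ST1] is
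$$\partial_t\omega=\omega-\rho,\qquad \omega(0)=\omega_0\in2\pi c_1,\tag{0.1}$$
where $\rho$ is the $(1,1)$-part of the Bismut–Ricci form. It includes the Kähler–Ricci flow and the generalized Kähler–Ricci flow [ST2].

**Previous results.** For Kähler initial data, Perelman bounded the diameter, scalar curvature and Ricci potential [SeT]. Convergence when a soliton exists is due to Perelman, Tian–Zhu [TZ2], Tian–Zhang–Zhang–Zhu [TZZZ] and Dervan–Székelyhidi [DeS]. Subconvergence to a singular soliton in general, the Hamilton–Tian conjecture, is due to Chen–Wang [CW] and Bamler [B1].

For non-Kähler data, the best results I know are the following.

- Apostolov, Streets and Ustinovskiy [ASU] proved global existence for toric generalized Kähler data of symplectic type. Without symmetry, they proved subconvergence assuming bounded curvature. Their Conjecture 2.12 predicts global existence, and convergence when a Kähler–Einstein metric exists or, for invariant data, when a soliton exists.
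- Huang and Zhu [HZ] proved convergence for toric data.
- Streets [S3] proved the maximal existence conjecture on Kähler manifolds, so (0.1) exists for all $t\ge0$. He also proved convergence when $c_1<0$ or $c_1=0$.

This paper treats the remaining sign. In all three theorems, $\omega(t)$ solves (0.1) with an arbitrary pluriclosed $\omega_0\in2\pi c_1$.

**Theorem A.** *There are $C,\delta>0$ with $|\beta|_{\omega(t)}\le Ce^{-\delta t}$. The diameter, the Sobolev and Poincaré constants, and the generalized scalar curvature (defined in §1) are bounded uniformly in $t$. Moreover,*
$$\rho+i\partial\bar\partial f=\omega+(d\xi)^{1,1}$$
*for a function $f$ and a real $1$-form $\xi$ with $|f|+|df|\le C$ and $|\xi|\le Ce^{-\delta t}$.*

**Theorem B.** *If $X$ admits a Kähler–Ricci soliton $\omega_*\in2\pi c_1$, there is a smooth family $\Phi_t\in\mathrm{Aut}_0(X)$ with $\Phi_t^*\omega(t)\to\omega_*$ in $C^\infty$. If $X$ admits a Kähler–Einstein metric, then $\omega(t)$ itself converges to one, exponentially in every $C^k$.*

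**Theorem C.** *Every sequence $t_i\to\infty$ has a subsequence with the following properties. There are embeddings of $X$ by a fixed linear system $|-kK_X|$ whose images converge to a $\mathbb Q$-Fano variety $Y$. The metrics $\omega(t_i)$ converge smoothly on compact subsets of $Y_{\rm reg}$ to a Kähler–Ricci soliton $\omega_\infty$ with bounded local potentials on $Y$. The spaces $(X,\omega(t_i))$ converge in the Gromov–Hausdorff sense to the metric completion of $(Y_{\rm reg},\omega_\infty)$.*

**Corollary D.** *Let $(g,I,J)$ be a generalized Kähler structure of symplectic type on a Fano manifold $(M,J)$, with symplectic form in $2\pi c_1$. Then Theorem B holds for the normalized generalized Kähler–Ricci flow, and $I_t$ converges to $J$ in the same sense.*

Together with [S3] and [HZ], this settles [ASU, Conjecture 2.12] and removes its invariance hypothesis. When $X$ has no smooth soliton, I do not address whether $Y$ is independent of the subsequence.

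**Method.** The metric has a scalar potential $\varphi$ and a $1$-form potential $\gamma$, as in [S1]. The difficulty is that the maximum principle gives only $|\gamma|\le Ce^{t/2}$, and $\varphi$ need not be a Kähler potential. We first deduce the decay of $\beta=\partial\gamma$ from the entropy and the bound on total volume (§3). Pointwise estimates of Li–Yau type (§4) then allow repeated changes of $\gamma$ by exact forms, computed from the future of the flow. This iteration gives the decay of $\gamma$ and Perelman's estimates together (§5). Finally, a comparison with Kähler potentials controls the limiting entropy (§6) and gives a partial $C^0$ estimate (§8).

## 1. Evolution equations

Fix a Kähler metric $\hat\omega\in2\pi c_1$ and a volume form $\Omega$ with Ricci form $\hat\omega$. Put $V=\int\hat\omega^n$ and $dV=\omega^n/V$. We treat simultaneously the flows $\omega^\theta(t)$ starting from $(1-\theta)\hat\omega+\theta\omega_0$, for $0\le\theta\le1$. Positive constants $C,c,\delta$ may change from line to line. **They are independent of $t$ and $\theta$.**

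We identify $\omega=ig_{k\bar l}\,dz^k\wedge d\bar z^l$ with $g$, and likewise for other real $(1,1)$-forms. Repeated lower indices are summed in a unitary frame, and norms sum over all components. The two parts of the Chern connection are $\nabla$ and $\bar\nabla$. Put
$$T_{ki\bar l}=\partial_kg_{i\bar l}-\partial_ig_{k\bar l},\qquad \tau_i=g^{k\bar l}T_{ki\bar l},\qquad Q_{i\bar j}=T_{ip\bar k}\overline{T_{jp\bar k}}.$$
For a $(1,0)$-form $a$, put
$$(\bar\partial a)_{k\bar l}=\partial_{\bar l}a_k,\qquad Da=\operatorname{tr}\bar\partial a,\qquad d^{1,1}a=\bar\partial a+(\bar\partial a)^*.$$
Let $\Delta=D\partial$ and $\Box=\partial_t-\Delta$. With $S$ the second Chern–Ricci curvature, the flow is [ST1]
$$\dot g=g-\rho,\qquad \rho=S-Q=-d^{1,1}\tau-\partial\bar\partial\log\det g.\tag{1.1}$$
The pluriclosed condition and integration by parts give, respectively,
$$D\tau=\tfrac12|T|^2,\qquad \int Da\;e^{-p}dV=\int\langle a,\tau+\partial p\rangle\, e^{-p}dV.\tag{1.2}$$

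Define $(Na)_{k\bar p}=\overline{T_{pi\bar k}}\,a_i$ and $Ba=\bar\partial a-Na$. Then $\operatorname{tr}Na=\langle a,\tau\rangle$ and $|Na|^2=Q_{i\bar j}\bar a_ia_j$. Set
$$(La)_i=g^{k\bar l}\partial_{\bar l}(\partial_ka_i-\partial_ia_k)+\partial_iDa=\nabla_p\nabla_{\bar p}a_i+(N^*\bar\partial a)_i .$$
In $\Box|a|^2$ the terms containing $S$ cancel, and the torsion terms complete a square (cf. [S1]):
$$(\Box+1)|a|^2=-|\nabla a|^2-|Ba|^2+2\operatorname{Re}\langle\dot a-La,a\rangle.\tag{1.3}$$

### The dilaton

Following [S2], a *dilaton* is a solution of $\Box\phi=\frac12|T|^2$. Given one, define
$$\zeta=\tau+\partial\phi,\quad \chi=\log\frac{dV}{\Omega}-2\phi,\quad \sigma=\operatorname{tr}\rho+2D\zeta,\quad R=\sigma-|\zeta|^2,\quad \mu=e^{-\phi}dV .$$
We call $R$ the *generalized scalar curvature*. It is half the weighted scalar curvature of [S2, S3]. Since $\dot\phi=D\zeta$,
$$\rho+d^{1,1}\zeta=\hat g-\partial\bar\partial\chi,\qquad \dot\chi=n-\sigma,\qquad \Box\chi=n-\operatorname{tr}_g\hat g.\tag{1.4}$$
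Differentiating $\sigma=\operatorname{tr}_g(\hat g-\partial\bar\partial\chi)$ gives $(\Box+1)\sigma=|\rho|^2+2\operatorname{Re}\langle\rho,\bar\partial\zeta\rangle$. Differentiating $\tau$ gives $\dot\tau=N^*\rho+L\tau-\partial D\tau$, so $\dot\zeta-L\zeta=N^*\rho$. Thus, with $E=\rho+B\zeta$,
$$(\Box+1)|\zeta|^2=-|\nabla\zeta|^2-|B\zeta|^2+2\operatorname{Re}\langle\rho,N\zeta\rangle,\qquad(\Box+1)R=|E|^2+|\nabla\zeta|^2.\tag{1.5}$$
Two applications of (1.2) give, for any function $y$,
$$\frac d{dt}\int y\,d\mu=\int\big(\Box y+(n-R)y\big)\,d\mu.\tag{1.6}$$

### Potentials

A *decomposition* is a real function $\varphi$ and a $(1,0)$-form $\gamma$ with
$$g=\hat g+\partial\bar\partial\varphi+d^{1,1}\gamma.\tag{1.7}$$
One exists at $t=0$ by hypothesis. For any decomposition, $f=\chi+\varphi$ satisfies
$$g-\rho=\partial\bar\partial f+d^{1,1}(\gamma+\zeta),\qquad \sigma=n-\Delta f-2\operatorname{Re}D\gamma.\tag{1.8}$$
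A *gauge* is a family of decompositions with
$$\dot\gamma=\tau+\partial D\gamma+\gamma,\qquad \dot\varphi=f+2\phi-2\operatorname{Re}D\gamma.\tag{1.9}$$
Every decomposition extends forward in time to a gauge. First solve $\dot\gamma^0=\tau+\gamma^0$ and $\dot\varphi^0=\log(dV/\Omega)+\varphi^0$, which preserve (1.7). Then solve $\Box h=h+D\gamma^0$ with zero initial value, and take $(\varphi^0-2\operatorname{Re}h,\ \gamma^0+\partial h)$. In any gauge,
$$\dot\gamma=L\gamma+\gamma,\qquad \Box D\gamma=\langle\bar\partial\gamma,\rho\rangle+\tfrac12|T|^2,\qquad\Box f=f+2\phi.\tag{1.10}$$
In particular, $\Box(e^{-t}|\gamma|^2)\le0$.

The torsion potential is $\beta=\partial\gamma$, and $\nabla_{\bar l}\beta_{ki}=T_{ki\bar l}$. Tracing $\partial\partial\omega=0$ gives $(\partial\tau)_{ki}=\nabla_pT_{ki\bar p}$. Hence $\dot\beta=\nabla_p\nabla_{\bar p}\beta+\beta$, and as in [S1],
$$\Box|\beta|^2\le-|\nabla\beta|^2-|T|^2.\tag{1.11}$$

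The form $F=\omega-i\beta+i\bar\beta$ is closed and cohomologous to $\hat\omega$. Since the forms $(\beta\wedge\bar\beta)^l$ are positive, $F^j\ge\omega^j$ on every complex $j$-plane. In particular $\int dV\le1$.

Unless stated otherwise, $\phi$ is the dilaton with $\phi(0)=0$. Apply the maximum principle to $\phi$, to $|\beta|^2+2\phi$ and to $R$. Then use $F^n\le C\omega^n$, and (1.6) with $y=1$. This gives
$$|\beta|+|\phi|\le C,\qquad R\ge-C,\qquad c\le\mu(X)\le C,\qquad\int_t^{t+1}\!\!\int|R|\,d\mu\le C.\tag{1.12}$$

**Lemma 1.1.** *(a) Let $\tilde g$ be Kähler with bisectional curvature at most $C$. If $|w|\le C$ and $\Box w\ge\operatorname{tr}_g\tilde g-C$ on $X\times[s,s+1]$, then $\tilde g\le C'g(s+1)$.*

*(b) Suppose that on a coordinate ball, during a time interval, $g$ is uniformly equivalent to the Euclidean metric and $|\beta|\le C$. Then all derivatives of $g$ satisfy uniform interior bounds.*

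*Proof.* Since $Q\ge0$, the Chern–Lu inequality gives
$$\Box\log\operatorname{tr}_g\tilde g\le C\operatorname{tr}_g\tilde g.\tag{1.13}$$
For (a), apply the maximum principle to $(t-s)\log\operatorname{tr}_g\tilde g-Aw$ with $A$ large. Part (b) is the main theorem of [JS], after rescaling. ∎

**Remark.** For completeness, here is a short proof of the case of Streets's existence theorem that we use. Work on a finite interval $[0,t_1)$, where $|\gamma|$ and $f$ are bounded. By (1.3) and (1.10), the function $U=\operatorname{Re}(D\gamma-\langle\gamma,\zeta\rangle)$ satisfies
$$\Box U=\operatorname{Re}\langle B\gamma,E\rangle+\operatorname{Re}\langle\nabla\gamma,\nabla\zeta\rangle+\tfrac12|T|^2.$$
So $-U-\eta e^tR+(4\eta)^{-1}e^{-t}|\gamma|^2$ is a subsolution for every $\eta>0$. Taking $\eta$ small gives $-\operatorname{Re}D\gamma\le\sigma/4+C$, hence $\dot f\le C-\sigma/2$. Thus $\int_0^t\sigma$ and $\chi$ are bounded. Now (1.4), (1.13) and Lemma 1.1(b) extend the flow past $t_1$.

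## 2. Entropy and the heat equation

For a smooth probability measure $\nu=e^{-p}dV$, put $a=\tau+\partial p$. For $0<r\le1$, define the following version of Perelman's entropy (cf. [ASU]):
$$\mathcal F=\int(\operatorname{tr}\rho+|a|^2)\,d\nu,\qquad \mathcal W_r=r\mathcal F+\int(p-|\beta|^2)\,d\nu-n\log r .$$
By (1.2), for any dilaton,
$$\mathcal F=\int\big(R+|\partial(p-\phi)|^2\big)d\nu=\int\big(\operatorname{tr}(\rho+Ba)+\tfrac12|T|^2\big)d\nu.\tag{2.1}$$

A *conjugate heat flow* is a family $\nu_t$ with $\frac d{dt}\int y\,d\nu=\int\Box y\,d\nu$. It exists backward in time from any final value. Along it,
$$\dot{\mathcal F}=\int\big(|\rho+Ba|^2+|\nabla a|^2\big)d\nu-\mathcal F,\qquad \frac d{dt}\int p\,d\nu=n-\mathcal F+\frac12\int|T|^2d\nu .$$
For the first identity, use (1.5) and (2.1) with the dilaton that equals $p$ at the given time. The second follows from (1.2). If $\dot r=r-1$, these identities and (1.11) give
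$$\frac d{dt}\mathcal W_r\ge\int\Big(r\big|\rho+Ba-\tfrac gr\big|^2+r|\nabla a|^2+\tfrac12|T|^2\Big)d\nu.\tag{2.2}$$
At $t=0$ the usual logarithmic Sobolev inequality gives $\mathcal W_r\ge-C$ for all $r\in(0,1]$. By (2.2) this persists. Thus, whenever $y>0$ and $\int y\,d\mu=1$,
$$\int y\log y\,d\mu\le r\int\Big(Ry+\frac{|\partial y|^2}y\Big)d\mu-n\log r+C\qquad(0<r\le1).\tag{2.3}$$

Let $P_{s,t}$ be the solution operator of $\Box h=0$. The next lemma uses arguments of Davies [Dv], Hein–Naber [HN] and Hamilton. Its role here was suggested by [B2, JST].

**Lemma 2.1.** *Let $h$ be a real function.*

*(a) If $h\ge0$ and $0<t-s\le1$, then $P_{s,t}h\le C(t-s)^{-n}\int h\,d\mu_s$.*

*(b) $|\partial P_{s,t}h|^2\le e^{s-t}P_{s,t}|\partial h|^2$, and $P_{s,t}(h^2)-(P_{s,t}h)^2\le2P_{s,t}|\partial h|^2$.*

*(c) $\operatorname{osc}P_{s,s+1}h\le C\sup|\partial h|$.*

*(d) If $0\le h\le1$ and $\sup P_{s,s+2}h\ge\eta>0$, then $\inf P_{s,s+2}h\ge c(\eta)>0$. Consequently $\operatorname{osc}P_{s,s+2}h\le(1-c)\operatorname{osc}h$ for all $h$.*

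*Proof.* Write $h$ also for the heat solution.

(a) At time $s+x(t-s)$, with $0<x<1$, put $q=(1-x)^{-1}$ and $y=h^q/\int h^qd\mu$. By (1.6),
$$\frac d{dx}\log\|h\|_{L^q(\mu)}=\int y\log y\,d\mu-(t-s)(1-x)\int\Big(x\frac{|\partial y|^2}y+(R-n)y\Big)d\mu .$$
By $R\ge-C$ and (2.3), this is at most $C-n\log\big((t-s)x(1-x)\big)$. Integrate in $x$.

(b) The first inequality follows from (1.3). The second follows from the first and $\Box h^2=-2|\partial h|^2$.

(c) Suppose $|\partial h|\le1$, and let $z$ be any value of $P_{s,s+1}h$. By (b), Chebyshev's inequality and (a), $\mu_s\{|h-z|\le2\}\ge c$. The values $z$ fill an interval, and $\mu(X)\le C$. So this interval has bounded length.

(d) For $a=\partial h$ we have $\partial_k|a|^2=(\nabla_ia_k)\bar a_i+a_i\overline{(Ba)_{i\bar k}}$. With (1.3), this gives $\Box(|\partial h|^2/h)\le0$. Hence $(t-s)|\partial h|^2/h+h\log h$ is a nonpositive subsolution. So $u=(1-\log h)^{1/2}$ satisfies $|\partial u|\le1$ at time $s+1$.

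By (b) and (c), there is a constant $u_0\ge1$ with $P_{s+1,s+2}(u-u_0)^2\le C$. Since $h=e^{1-u^2}$, Chebyshev's inequality gives
$$\tfrac12e^{-(u_0+C)^2}\le h(\cdot,s+2)\le Cu_0^{-2}.$$
This proves the first claim. For the second, apply it to $h$ or $1-h$ with $\eta=\frac12$. ∎

Write $\mathcal W=\mathcal W_1$, and let $\mathcal D$ be the right side of (2.2) for $r=1$. Put $m(\omega)=\inf_\nu\mathcal W$ and $m(t)=m(\omega(t))$. Then $m(t)$ is nondecreasing. It is bounded above, by testing with $\mu/\mu(X)$ and using (1.12).

For each integer $j\ge0$, choose a measure with $\mathcal W\le m(j+4)+2^{-j}$ at time $j+4$. Let $\nu^j$ be its conjugate heat flow, and put $e_j=m(j+4)-m(j)+2^{-j}$. Then, on $[j,j+1]$,
$$\mathcal W(\nu^j)\le m(t)+e_j,\qquad\int_j^{j+1}\mathcal D\,dt\le e_j,\qquad\sum_je_j\le C.\tag{2.4}$$
Moreover, $\nu^j=e^{-p}dV$ satisfies, on the same interval,
$$p\ge-C,\qquad\int|p|\,d\nu^j\le C,\qquad\int_j^{j+1}\!\!\int|\partial p|^2d\nu^j\le C.\tag{2.5}$$
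The first bound is Lemma 2.1(a). The second follows from Jensen's inequality $\int p\,d\nu\le\log\int dV\le0$. Hence $\mathcal F\le C$. The third follows from (2.1) and $\Box(C-\phi)^2\le-2|\partial\phi|^2$.

## 3. Decay of the torsion potential

**Proposition 3.1.** *After subtracting a bounded constant from $\phi$, we have $|\beta|+|\phi|\le Ce^{-\delta t}$.*

*Proof.* Let $b(t)=\sup|\beta|^2$, which is nonincreasing. We claim that for some $\delta>0$,
$$e_j\le\delta\quad\Longrightarrow\quad b(j+4)\le(1-\delta)\,b(j).\tag{3.1}$$
By (2.4), this gives exponential decay of $\beta$.

Suppose (3.1) fails. Then there is a sequence of pairs $(\theta,j)$ with $e_j\to0$ and $b(j+4)/b(j)\to1$. Put $\tilde\beta=\beta/\sqrt{b(j)}$ and $\nu=\nu^j$.

The heat solution starting from $1-|\tilde\beta|^2$ at time $j+1$ stays below $1-|\tilde\beta|^2$. So its infimum at time $j+4$ tends to $0$. By Lemma 2.1(d), its supremum does too. Thus $\int|\tilde\beta|^2d\nu_{j+1}\to1$. By (1.11), (2.4) and (2.5), we can choose times in $[j,j+1]$ at which
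$$\int|\tilde\beta|^2d\nu\to1,\qquad \mathcal D+\int\big(|\nabla\tilde\beta|^2+|\bar\nabla\tilde\beta|^2\big)d\nu\to0,\qquad\int|\partial p|^2d\nu\le C.\tag{3.2}$$
We work at these times.

*Step 1: an identity for $p$.* Fix a smooth function $\Psi$ with compactly supported derivative. Let $v=\Psi(p)-\int\Psi(p)\,d\nu$. Then
$$\mathcal W((1+\varepsilon v)\nu)=\mathcal W(\nu)+\varepsilon\int\Big(v\big(\operatorname{tr}\rho+|a|^2+p-|\beta|^2\big)-2\operatorname{Re}\langle a,\partial v\rangle\Big)d\nu+O(\varepsilon^2),$$
uniformly along the sequence. By (2.4), the coefficient of $\varepsilon$ tends to $0$. Also $\int v\operatorname{tr}(\rho+Ba-g)\,d\nu\to0$. By (1.2) and (3.2), this says
$$\int\Big(v\big(\operatorname{tr}\rho+|a|^2\big)-\operatorname{Re}\langle a,\partial v\rangle\Big)d\nu\to0.$$
Subtracting, and using $\int|\tau|^2d\nu\to0$, we obtain
$$\int\Psi'(p)|\partial p|^2d\nu=\int v\,(p-|\beta|^2)\,d\nu+o(1).\tag{3.3}$$

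*Step 2: a cutoff.* By (2.5), fix $K\ge2$ with $\nu\{p\le K\}\ge\frac12$. Let $\eta>0$. Since $\int^\infty dx/x$ diverges, there is a smooth nonincreasing function $\kappa$ with $\kappa=1$ on $(-\infty,K]$, $\kappa=0$ near $+\infty$, and $|\kappa'(x)|\le\eta/x$ for $x\ge K$.

Take $\Psi(x)=\int_{-\infty}^xe^y|\kappa'(y)|\,dy$. It vanishes for $x\le K$ and is at most $2\eta e^x/x$ for $x\ge K$. Since $\int e^pd\nu=\int dV\le1$, (3.3) and (2.5) give
$$\int|\kappa'(p)|\,|\partial p|^2\,dV\le C\eta+o(1),\tag{3.4}$$
with $C$ independent of $\eta$.

*Step 3: a Bochner argument.* On the support of $\kappa(p)$ we have $dV\le C(\eta)\,d\nu$. Let $\Theta^{k\bar l}=\overline{\tilde\beta_{ki}}\tilde\beta_{li}$, a nonnegative tensor with trace $|\tilde\beta|^2\le1$. Integrate the identity
$$\langle[\nabla_k,\nabla_{\bar k}]\tilde\beta,\tilde\beta\rangle=-2\,\Theta\cdot S$$
by parts against $\kappa(p)\,dV$. Each resulting term contains a first derivative of $\tilde\beta$. So (3.2) gives $\int\kappa(p)\,\Theta\cdot S\,dV\to0$. The same holds with $Q$ or $Na$ in place of $S$, since $\int|T|^2d\nu\to0$.

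Now $\rho+Ba=S-Q+\bar\partial a-Na$ and $\mathcal D\to0$. Therefore
$$\int\kappa(p)|\tilde\beta|^2dV=\int\kappa(p)\,\Theta\cdot\bar\partial a\,dV+o(1)=-\int\kappa'(p)\,\Theta^{k\bar l}p_kp_{\bar l}\,dV+o(1).$$
The right side is at most $C\eta+o(1)$, by (3.4). The left side is at least $c-o(1)$, since $dV\ge c\,d\nu$ and $\nu\{p\le K\}\ge\frac12$. For small $\eta$ this is a contradiction, which proves (3.1).

Finally, (1.11) gives $0\le\phi(t)-P_{s,t}\phi(s)\le b(s)$ for $t\ge s$. By Lemma 2.1(d), $\operatorname{osc}\phi$ decays exponentially. The same inequality then shows that $\phi$ converges exponentially to a constant. ∎

We keep this normalization of $\phi$ from now on.

## 4. Pointwise estimates

Put $G=|\nabla\beta|^2+|T|^2+|\partial\phi|^2$. When $|\phi|\le\frac12$,
$$\Box(|\beta|^2+\phi^2)\le-\tfrac12G,\qquad|\zeta|^2\le CG.\tag{4.1}$$

**Lemma 4.1.** *There are $\epsilon_0,C>0$, depending only on $n$, with the following property. Let $a$ be $\gamma$ or $\partial f$ in some gauge. Suppose $|\beta|^2+\phi^2\le\epsilon^2$ and $|a|\le K$ on $X\times[s,s+1]$, where $0<\epsilon\le\min(\epsilon_0,K)$. Then at time $s+1$,*
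$$|\zeta|\le C\epsilon\sqrt{1+\sigma_+},\qquad|\operatorname{Re}Da|\le CK\sqrt{1+\sigma_+}.$$

*Proof.* Let $w=\epsilon^{-2}(|\beta|^2+\phi^2)\in[0,1]$. Then
$$\Box w\le-\tfrac12\epsilon^{-2}G,\qquad|\partial w|\le C\epsilon^{-1}\sqrt G,\qquad\big|\partial|\zeta|^2\big|\le|\zeta|\big(|\nabla\zeta|+|B\zeta|+\sqrt G|\zeta|\big).$$
Substituting $\rho=E-B\zeta$ in (1.5) gives
$$(\Box+1)|\zeta|^2\le-|\nabla\zeta|^2-\tfrac12|B\zeta|^2+2G|\zeta|^2+2|E|\sqrt G\,|\zeta|.$$
Choose $A$ large and then $\epsilon_0$ small. The product rule and Young's inequality give
$$(\Box+1)\big((A+w)|\zeta|^2\big)\le-|B\zeta|^2-\tfrac18\epsilon^{-2}G|\zeta|^2+C\epsilon^2|E|^2 .$$
For a small dimensional constant $c_1>0$, put
$$Z=c_1\epsilon^{-2}(A+w)|\zeta|^2-R,\qquad\mathcal N=|\rho|^2+\epsilon^{-2}|\bar\partial\zeta|^2+\epsilon^{-4}|\zeta|^4 .$$
By (1.5), $(\Box+1)Z\le-c\mathcal N$. The definition of $R$ gives $Z^2\le C\mathcal N$. Hence
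$$\Box Z\le C-c_2\mathcal N\le C-cZ^2.$$
So $Z\le C$ on $[s+\frac12,s+1]$. Since $Z\ge c\epsilon^{-2}|\zeta|^2-\sigma$, the first estimate follows.

For either choice of $a$, (1.10) gives $|\dot a-La-a|\le2\sqrt G$. Also, $\Box Da-\langle\bar\partial a,\rho\rangle$ equals $\frac12|T|^2$ for $a=\gamma$, and $2D\zeta-|T|^2$ for $a=\partial f$. By (1.3) and $K\ge\epsilon$, the bounded function $y=K^{-2}|a|^2+Cw$ satisfies
$$\Box y\le C-\tfrac12K^{-2}|\bar\partial a|^2-\epsilon^{-2}G.$$
Let $U=\pm(t-s-\frac12)K^{-1}\operatorname{Re}Da$. For every constant $\eta\in(0,1]$,
$$\Box U\le\frac CK\big(|\bar\partial a|(1+|\rho|)+G+|\bar\partial\zeta|\big)\le c_2\eta\,\mathcal N+\frac C\eta\big(1+K^{-2}|\bar\partial a|^2+\epsilon^{-2}G\big).$$
So $\Box(U+\eta Z+C'y/\eta)\le C/\eta$ for a suitable $C'$. This function is at most $C/\eta$ at time $s+\frac12$. Since $-Z\le\sigma$, at time $s+1$ we get
$$|\operatorname{Re}Da|\le CK(\eta\sigma_++\eta^{-1}).$$
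At a given point, choose $\eta=(1+\sigma_+)^{-1/2}$. ∎

## 5. Proof of Theorem A

**Proposition 5.1.** *We have $|\sigma|\le C$ and $|\zeta|\le Ce^{-\delta t}$. For some integer $t_0\le C$ there is a smooth family of decompositions $(\varphi,\gamma)$, $t\ge t_0$, such that $f=\chi+\varphi$ satisfies*
$$\operatorname{osc}f+|\partial f|\le C,\qquad|\gamma|+|\operatorname{Re}D\gamma|+\operatorname{osc}(\dot\varphi-f)\le Ce^{-\delta t}.$$

*Proof.* Let $s$ be large, and let $\epsilon=Ce^{-\delta s}$ bound $(|\beta|^2+\phi^2)^{1/2}$ on $[s,\infty)$. Take a gauge on $[s,\infty)$. Let $K=\sup|\gamma|$ and $M=\sup|\partial f|$ at time $s$. We construct a new gauge and estimate the corresponding quantities $K',M'$ at time $s+3$. Let $\ell\ge5$ be a constant to be chosen. Only constants marked $C_\ell$ depend on it.

*Step 1: bounds on $[s+1,s+\ell]$.* We have $|\gamma|\le e^{(t-s)/2}K$. By (1.3), (1.10) and (4.1),
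$$y=|\partial f|^2+4(|\beta|^2+\phi^2)\quad\text{satisfies}\quad\Box y\le3y.\tag{5.1}$$
Lemma 4.1 and (1.8) give $|\sigma-n|\le C_\ell(K+M+\epsilon)\sqrt{1+\sigma_+}$. Therefore
$$|\sigma|\le C_\ell(1+K+M)^2,\qquad|\zeta|\le C_\ell\,\epsilon\,(1+K+M).\tag{5.2}$$

*Step 2: a change of gauge.* Put $s_1=s+1$ and $g_1=g(s_1)$. For $t\ge s_1$ we have $\int F(t)\wedge F(s_1)^{n-1}=V$. Also $F(s_1)=\omega(s_1)+O(\epsilon)$ and $|F(t)|_{g_1}\le C\operatorname{tr}_{g_1}g(t)$. For small $\epsilon$ it follows that $\int\operatorname{tr}_{g_1}g(t)\,dV_{s_1}\le2n$. Hence every $(1,0)$-form $a$ satisfies
$$\|a\|_{L^2(g_1)}\le C\sup|a|_{g(t)}\qquad\text{for all }t\ge s_1.\tag{5.3}$$
Write (1.9) as $\partial_t(e^{-t}\gamma)=e^{-t}\big(\zeta+\partial(D\gamma-\phi)\big)$ and integrate. This gives a complex function $h$ with
$$\gamma':=\gamma(s_1)+\partial h=e^{1-\ell}\gamma(s+\ell)-\int_{s_1}^{s+\ell}e^{s_1-t}\zeta(t)\,dt .$$
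By (5.2) and (5.3),
$$\Lambda:=\|\gamma'\|_{L^2(g_1)}\le Ce^{-\ell/2}K+C_\ell\,\epsilon\,(1+K+M).\tag{5.4}$$
The identity $\int dh\wedge d\bar h\wedge F(s_1)^{n-1}=0$ gives $\|\partial\bar h\|_{L^2}\le2\|\partial h\|_{L^2}$. So $\|\partial\operatorname{Re}h\|_{L^2}\le C(K+\Lambda)$.

Extend $h$ forward by $\Box h=h$. Then $(\varphi',\gamma')=(\varphi-2\operatorname{Re}h,\ \gamma+\partial h)$ is a gauge, with $f'=f-2\operatorname{Re}h$. Both $e^{-t}|\gamma'|^2$ and $e^{-t}|\partial\operatorname{Re}h|^2$ are subsolutions. By Lemma 2.1(a), on $[s+2,s+5]$,
$$|\gamma'|\le C\Lambda,\qquad|\partial(f-f')|\le C(K+\Lambda).\tag{5.5}$$

*Step 3: an improved bound for $f$.* Let $\tilde f=f-\inf f$. By (1.10), (5.1) and Lemma 2.1(c), $\tilde f\le C(M+\epsilon)$ on $[s+1,s+2]$. Multiply the second identity of (1.8) by $\tilde f$ and use (1.2):
$$\int\tilde f\,(n-\sigma)\,d\mu=\operatorname{Re}\int\langle\partial f+2\gamma,\ \tilde f\zeta-\partial f\rangle\,d\mu.$$
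Thus
$$\int|\partial f|^2d\mu\le C\int\big(\tilde f|\sigma|+\tilde f^2|\zeta|^2+|\gamma|^2\big)d\mu.$$
On this time interval, (4.1), (1.6) and (1.12) give $\iint|\zeta|^2d\mu\,dt\le C\epsilon^2$ and $\iint|\sigma|\,d\mu\,dt\le C$. So at some time in $[s+1,s+2]$ we have $\int|\partial f|^2d\mu\le C(1+M+\epsilon^2M^2+K^2)$. By (5.1) and Lemma 2.1(a),
$$\sup|\partial f|(s+3)\le C\big(1+\sqrt M+\epsilon M+K\big).\tag{5.6}$$

*Step 4: iteration.* Fix $\ell$ large, and then an integer $s_0$ large. For $s\ge s_0$, (5.4)–(5.6) give, with some $C_1\ge1$,
$$K'\le\tfrac12K+C\epsilon(1+K+M),\qquad M'\le\tfrac12M+C_1(1+K).$$
After increasing $s_0$, we get $M'+4C_1K'\le\frac78(M+4C_1K)+C$.

Iterate at the times $s=s_0+3j$, starting from the initial gauge. Then $K$ and $M$ stay bounded, and the first inequality shows that $K$ decays exponentially. Now (5.2) gives the bounds on $\sigma$ and $\zeta$.

On $[s+1,s+5]$, the gauge used at time $s$ satisfies all the required estimates, by Lemma 4.1, Lemma 2.1(c) and (1.9). By (5.5) and Lemma 2.1(c), $\operatorname{osc}(\varphi-\varphi')\le Ce^{-\delta s}$ on $[s+4,s+5]$. On that interval, pass from one gauge to the next by a smooth convex combination depending only on $t$. This preserves (1.7) and the estimates. ∎

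We use these decompositions from now on. Add functions of $t$ to $f$ and to $\varphi$ so that
$$\pi:=\frac{e^{-\varphi}\Omega}{\int e^{-\varphi}\Omega}=e^{-f-2\phi}dV,\qquad|f|\le C,\qquad|\dot\varphi-f|\le Ce^{-\delta t},\qquad|\varphi(t_0)|\le C.\tag{5.7}$$
This does not affect (1.8), which gives the last assertion of Theorem A.

We now have $|R|\le C$. By the standard equivalence [Dv], (2.3) gives the Sobolev inequality
$$\|h\|^2_{L^{2n/(n-1)}(\mu)}\le C\int(|\partial h|^2+h^2)\,d\mu.$$
Hence balls of radius $r\le1$ have volume at least $cr^{2n}$. Since the total volume is bounded, so is the diameter.

Let $h\ge0$ with $\int h\,d\mu_s=1$. Lemma 2.1(a) gives $P_{s,s+1}h\le C$, and (1.6) gives $\sup P_{s,s+3}h\ge c$. By Lemma 2.1(d) and homogeneity,
$$c\int h\,d\mu_s\le P_{s,s+3}h\le C\int h\,d\mu_s\qquad\text{for all }h\ge0.\tag{5.8}$$
With Lemma 2.1(b), this gives a uniform Poincaré inequality for $\mu$. Theorem A is proved. ∎

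## 6. The limit of the entropy

Put $H(t)=-\int f\,d\pi$. For a Kähler metric $\omega'\in2\pi c_1$, define $f',\pi'$ and $H(\omega')$ in the same way, with $\gamma=0$ and $\phi=0$. This is the $H$-functional [He]. Since $\operatorname{tr}\rho'=n-\Delta'f'$,
$$m(\omega')\le\mathcal W(\pi')=n-H(\omega').\tag{6.1}$$

**Lemma 6.1.** *Write $\nu^j=e^{-p}dV$ and $q=p-f$. For $j\ge t_0$,*
$$\Big(\int_j^{j+1}\!\!\int(q^2+|\partial q|^2)\,d\mu\,dt\Big)^{1/2}+\int_j^{j+1}|m+H-n|\,dt\le C\big(e_j^{1/4}+e^{-\delta j}\big).$$

*Proof.* By (5.8), $|p|\le C$, so $|q|\le C$. By (1.8),
$$\operatorname{Re}\operatorname{tr}(\rho+Ba-g)=\operatorname{Re}D(\partial q+\tau-2\zeta-2\gamma)-\operatorname{Re}\langle a,\tau\rangle,\qquad a=\partial q+\partial f+\tau .$$
Multiply by $q$ and integrate against $\mu$. By (1.2) and Proposition 5.1,
$$\int|\partial q|^2d\mu\le C\big(\sqrt{\mathcal D}+\mathcal D+e^{-\delta t}\big).$$
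The Poincaré inequality and $\int e^{2\phi-q}d\pi=1$ give the same bound for $\int q^2d\mu$. Next,
$$\int p\,d\nu^j=\int(f+q)e^{2\phi-q}d\pi=-H+O\big(\|q\|_{L^2}+e^{-\delta t}\big),$$
and (2.1) gives $\mathcal F=n+O(\sqrt{\mathcal D}+\mathcal D)$. Integrate in time and use (2.4). ∎

For a Kähler potential $u$, write $\omega_u=\hat\omega+i\partial\bar\partial u$ and $dV_u=\omega_u^n/V$. For any function $u$, put $\mathcal L(u)=-\log\int e^{-u}\Omega$.

We use three known facts about the weak geodesic $w_s$, $0\le s\le1$, joining smooth Kähler potentials $u$ and $v$. It is Lipschitz and convex in $s$.

- $\mathcal L(w_s)$ is convex in $s$ [Be].
- At $s=0$ and $s=1$, $\int\dot w_s\,dV_{w_s}=\mathcal E(v)-\mathcal E(u)$, where $\mathcal E$ is the Monge–Ampère energy.
- At $s=0$ and $s=1$, $\int|\dot w_s|\,dV_{w_s}=d_1(u,v)$, and $d_1$ is a metric [Da].

The next lemma combines a least action principle (cf. [Le]) with a convexity argument from [He, DeS].

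**Lemma 6.2.** *Let $u_0=0,u_1,\dots,u_l$ be Kähler potentials and let $\eta>0$. If $\int e^{-(u_k-u_{k-1})/\eta}\,dV_{u_k}\le1$ for $1\le k\le l$, then $\mathcal L(u_l)\ge\mathcal L(0)-l\eta H(\hat\omega)$.*

*Proof.* Define
$$d_-(u,v)=\tfrac12\big(d_1(u,v)+\mathcal E(u)-\mathcal E(v)\big)=\int(-\dot w_s)_+\,dV_{w_s}\qquad(s=0,1).$$
This satisfies the triangle inequality. Convexity gives $\dot w_1\ge v-u$, so $d_-(u,v)\le\int(u-v)_+dV_v$.

Let $w$ be the geodesic from $0$ to $u_l$, and put $z=\dot w_0/(l\eta)$. For $x\in\mathbb R$, apply the triangle inequality to the potentials $u_k-k\eta x$:
$$\int(x-z)_+\,dV_0\le\frac1l\sum_{k=1}^l\int\Big(x-\frac{u_k-u_{k-1}}\eta\Big)_+dV_{u_k}.$$
Multiplying by $e^{-x}$ and integrating in $x$ gives $\int e^{-z}dV_0\le1$.

Write $\hat\pi=\Omega/\int\Omega=e^{-\hat f}dV_0$. Jensen's inequality gives $\int(\hat f-z)\,d\hat\pi\le0$, that is, $\int z\,d\hat\pi\ge-H(\hat\omega)$. Convexity of $\mathcal L(w_s)$ gives $\mathcal L(u_l)-\mathcal L(0)\ge l\eta\int z\,d\hat\pi$. ∎

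**Proposition 6.3.** *For $t\ge1$, $m(t)\ge n-H(\hat\omega)-Ct^{-1/4}$.*

*Proof.* Fix an integer $t_1>t_0$. Divide $[t_0,t_1]$ by points $s_k=t_0+k\eta$, $0\le k\le l$. Starting from $u_0=0$, use the Aubin–Yau theorem to solve
$$dV_{u_k}=e^{(u_k-u_{k-1})/\eta}\,\pi(s_k).$$
These potentials satisfy the hypothesis of Lemma 6.2.

At a maximum point of $u_k-\varphi(s_k)$ we have $0<g_{u_k}\le g-d^{1,1}\gamma$. The arithmetic–geometric mean inequality gives $\omega_{u_k}^n\le e^{-2\operatorname{Re}D\gamma}\omega^n$ there. So at that point,
$$\frac{u_k-u_{k-1}}\eta\le f+2\phi-2\operatorname{Re}D\gamma\le\dot\varphi(s_k)+Ce^{-\delta s_k}.$$
Hence
$$\max\big(u_k-\varphi(s_k)\big)\le\max\big(u_{k-1}-\varphi(s_{k-1})\big)+C\eta e^{-\delta s_k}+O(\eta^2),$$
where only the last term depends on $t_1$ and the particular flow. For small $\eta$ we conclude that $u_l\le\varphi(t_1)+C$.

By (5.7), $\frac d{dt}\mathcal L(\varphi)=-H+O(e^{-\delta t})$. Since $\mathcal L$ is increasing, Lemma 6.2 yields
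$$\int_{t_0}^{t_1}H\,dt\le(t_1-t_0)H(\hat\omega)+C.$$
By (2.4), $\sum_{j\le t_1}e_j^{1/4}\le Ct_1^{3/4}$. Lemma 6.1 and the monotonicity of $m$ finish the proof. ∎

## 7. Proof of Theorem B and Corollary D

Let $\omega_*$ be a soliton and put $m_*=n-H(\omega_*)$. The flow from $\omega_*$ moves by automorphisms, so $m$ is constant along it. Apply Proposition 6.3 to this flow, with $\hat\omega$ any Kähler metric $\omega'\in2\pi c_1$. With (6.1), this gives
$$m(\omega')\le n-H(\omega')\le m(\omega_*)\le m_*.\tag{7.1}$$
Now take $\hat\omega=\omega_*$. Then $m(\omega^\theta(t))\ge m_*-Ct^{-1/4}$, uniformly in $\theta$.

**Lemma 7.1.** *Let $t_i\to\infty$, $\theta_i\in[0,1]$ and $\Phi_i\in\mathrm{Aut}_0(X)$. Suppose the metrics $\Phi_i^*\omega^{\theta_i}(t_i)$ are uniformly equivalent to $\omega_*$. Then a subsequence converges smoothly to a point of the $\mathrm{Aut}_0(X)$-orbit of $\omega_*$.*

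*Proof.* Pull back the flows and their dilatons by $\Phi_i$, and form $\chi$ using the fixed volume form $\Omega$. Then $\chi$ is bounded at time $t_i$. Since $\dot\chi=n-\sigma$ is bounded, $\chi$ is bounded on $[t_i-3,t_i+1]$.

By (1.4) and Lemma 1.1(a) with $w=-\chi$, the metrics are bounded below on $[t_i-2,t_i+1]$. The bound on the volume form then bounds them above. By Lemma 1.1(b), a subsequence of the time-translated flows converges smoothly on $[-1,0]$. The limit $\omega'(s)$ is Kähler, since $\beta\to0$.

As $m$ is upper semicontinuous, $m(\omega'(s))\ge m_*$. By (7.1), $m(\omega'(s))\equiv m_*$, and $\pi'$ minimizes $\mathcal W$ at $s=0$. Along the conjugate heat flow ending at $\pi'$, (2.2) forces $\mathcal D\equiv0$. So $\omega'(0)$ is a Kähler–Ricci soliton. Solitons are unique modulo $\mathrm{Aut}_0(X)$ by [TZ1]. ∎

**Convergence modulo automorphisms.** We use continuity in the initial metric, an idea from [TZZZ]. Define the continuous function
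$$d(\omega)=\inf\{A\ge0:\ e^{-A}\omega_*\le\Phi^*\omega\le e^A\omega_*\text{ for some }\Phi\in\mathrm{Aut}_0(X)\}.$$
Fix $\eta>0$. By Lemma 7.1, for all large $t$ we have $d(\omega^\theta(t))\ne\eta$ for every $\theta$. But $d(\omega^\theta(t))$ is continuous in $\theta$ and vanishes at $\theta=0$. So $d(\omega(t))<\eta$.

Thus there are automorphisms $\Phi_t$ with $\Phi_t^*\omega(t)\to\omega_*$ in $C^0$. By Lemma 7.1, the convergence is smooth.

To make the family smooth in $t$, let $\Xi_s$ be the one-parameter group that pulls the soliton flow back to $\omega_*$. By continuous dependence on initial data, $(\Phi_j\Xi_s)^*\omega(j+s)\to\omega_*$ uniformly for $s\in[0,1]$. So the automorphisms $(\Phi_j\Xi_1)^{-1}\Phi_{j+1}$ approach the compact stabilizer of $\omega_*$. Multiply the $\Phi_j$ successively on the right by elements of this stabilizer, so that these automorphisms tend to the identity. The path $j+s\mapsto\Phi_j\Xi_s$ then has jumps tending to the identity, and can be smoothed.

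**Exponential convergence.** Suppose $\omega_*$ is Kähler–Einstein. The flow now has uniformly bounded geometry. By interpolation, $\beta$ and $T$ decay exponentially in every $C^k(g(t))$. So do $\phi$ and $\gamma$, by Schauder estimates for their linear equations in each gauge of §5.

Hence $\omega'=\omega_\varphi$ is Kähler for large $t$, and $\omega'-\omega$ and $f'-f$ decay exponentially in every $C^k(g(t))$. Also $R\to n$, and all spatial derivatives of $f$ are bounded. By (1.4), (1.8) and (5.7), $\Box f=f+c(t)+O(e^{-\delta t})$ for some function $c(t)$. Let $\bar f$ be the $\mu$-mean of $f$ and $I(t)=\int(f-\bar f)^2d\mu$. Then (1.6) gives
$$\dot I=(2+o(1))I-2\int|\partial f|^2d\mu+O(e^{-\delta t}).$$

At a fixed time, pull back by $\Phi_t$, so that $\omega'$ is close to $\omega_*$. The nonzero eigenvalues of $-\Delta_*$ are at least $1$. A unit eigenfunction $h$ with eigenvalue $1$ has holomorphic gradient $Z$. The Futaki invariant vanishes, so $\int Z(f')\,\omega'^n=0$. Therefore
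$$\Big|\int hf'\,\omega_*^n\Big|=\Big|\int Z(f')\,(\omega_*^n-\omega'^n)\Big|=o(1)\|\partial f'\|_{L^2}.$$
The spectral gap above $1$ now gives $\int|\partial f|^2d\mu\ge(1+c)I-Ce^{-\delta t}$. So $I$ decays exponentially.

By interpolation and (1.8), $\dot g$ decays exponentially in every $C^k(g(t))$. Thus $g(t)$ converges smoothly and exponentially. The limit satisfies $\beta=0$ and $\rho=g$. This proves Theorem B. ∎

**Proof of Corollary D.** The normalized generalized Kähler–Ricci flow is (0.1) at twice the speed. It preserves the generalized Kähler condition [ST2] and the symplectic type [ASU]. The symplectic form is closed with $(1,1)$-part $\omega$. Since $X$ has no holomorphic $2$-forms, it equals our form $F$. Finally $I_t=-F^{-1}J^*F$, so the smooth decay of $\beta$ gives $I_t\to J$. ∎

## 8. Proof of Theorem C

The proof compares $\varphi$ with the potential of a Kähler metric whose Ricci curvature is bounded below. Fix a large time $t$. Add a constant to $\varphi$ so that $\pi=e^{-\varphi}\Omega$ at this time. Let $\epsilon=Ce^{-\delta t}$ bound $|\beta|+|\gamma|+|\zeta|$. Norms $\|\cdot\|_q$ refer to $\mu$.

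**Lemma 8.1.** *Let $u$ be a Kähler potential and $v=\varphi-u$. Given $\eta,\Lambda>0$, the following hold for all $t$ beyond a time depending only on $\eta$, $\Lambda$ and the flow.*

*(a) If $\mu\{v\ge A\}\ge\eta$, then $v\ge A-C(\eta)$.*

*(b) If $\|dV_u/d\mu\|_{2n}\le\Lambda$, then $\|e^{v-\inf v}\|_q\le C(\Lambda)$ for $1\le q\le t$.*

*Proof.* (a) We have $\Delta v=n-2\operatorname{Re}D\gamma-\operatorname{tr}_gg_u\le C$. Test this with $y=(A-v)_+$. By (1.2),
$$\int|\partial y|^2d\mu\le C\int(y+\epsilon^2y^2)\,d\mu.$$
As $y$ vanishes on a set of measure $\eta$, the Poincaré inequality gives $\|y\|_2\le C(\eta)$. Moser iteration, with the uniform Sobolev inequality and the bounded drift $\zeta$, then bounds $\sup y$.

(b) Normalize $d^c$ by $dd^c=i\partial\bar\partial$, and put $\Gamma=i\bar\gamma-i\gamma$. Then $F-\omega_u=d(d^cv+\Gamma)$. On every complex $(j+1)$-plane, positivity of $(\beta\wedge\bar\beta)^l$ and Young's inequality give
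$$dv\wedge(d^cv+\Gamma)\wedge F^j\ge\tfrac12\,dv\wedge d^cv\wedge\omega^j-C\epsilon^2F^{j+1}.$$
Diagonalizing $\omega_u$ shows that this inequality survives wedging with $\omega_u^{n-1-j}$. Put $A_j=\int e^{qv}F^j\wedge\omega_u^{n-j}\ge0$. If $Cq\epsilon^2\le\frac12$, Stokes' theorem gives
$$A_{j+1}+q\int e^{qv}\,dv\wedge d^cv\wedge\omega^j\wedge\omega_u^{n-1-j}\le2A_j.$$
The condition holds for all $q\le t$ when $t$ is large. Induction on $j$ gives
$$\int|\partial e^{qv/2}|^2d\mu\le Cq\int e^{qv}dV_u.$$
By the Sobolev and Hölder inequalities,
$$\|e^v\|_{qn/(n-1)}\le(C(\Lambda)q)^{1/q}\,\|e^v\|_{2nq/(2n-1)}\qquad(1\le q\le t).$$
Iteration yields $\|e^v\|_t\le C\|e^v\|_2$. In particular $\|e^v\|_4\le C\|e^v\|_2$. By the Paley–Zygmund inequality, $v\ge\log\|e^v\|_2-C$ on a set of measure at least $c$. Now (a) gives $\inf v\ge\log\|e^v\|_2-C$. ∎

We use the following theorem of Liu and Székelyhidi [LS], which extends [DoS]. Consider polarized Kähler $n$-manifolds with $\mathrm{Ric}>-1$, bounded diameter, and volume bounded below. There is a uniform $k$ such that $L^2$-orthonormal bases $\{s_\alpha\}$ of sections of the $k$-th power of the polarization define embeddings, with $c\le\sum|s_\alpha|^2\le C$. Along any sequence, a subsequence of the images converges as algebraic varieties to a normal projective variety.

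**Proposition 8.2 (partial $C^0$ estimate).** *For large $t$ there is a Kähler metric $\omega'\in2\pi c_1$ with $\mathrm{Ric}(\omega')>-\omega'$ and $\operatorname{diam}\le C$, with the following property. Let $\omega_{FS}$ be $1/k$ times the Fubini–Study metric of the associated embedding. Then $\omega_{FS}=\hat\omega+i\partial\bar\partial u_{FS}$ with $|\varphi-u_{FS}|\le C$.*

*Proof.* By the theorems of Yau and Aubin, solve
$$dV_u=\pi,\quad\inf(\varphi-u)=0,\qquad\text{and then}\qquad dV_{u'}=e^{u'-2u}\,\Omega.$$
Put $\omega'=\omega_{u'}$, $v=\varphi-u$ and $v'=\varphi-u'$. Then
$$\mathrm{Ric}(\omega')=2\omega_u-\omega',\qquad dV_{u'}=e^{2v-v'}\pi.$$
Lemma 8.1(b) gives $\|e^v\|_t\le C$. Since $\int dV_{u'}=1$, we get $\inf v'\le C$ and $\int e^{-v'}d\pi\le1$. By Lemma 8.1(a), $v'\ge-C$. So $\|dV_{u'}/d\mu\|_{4n}\le C$, and Lemma 8.1(b) gives
$$v'\ge-C,\qquad\|e^{v'}\|_t\le C.\tag{8.1}$$

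To bound the diameter we adapt an argument of Fu, Guo and Song [FGS]. Let $B_1\subset B_2$ be concentric $\omega'$-balls of radii $1$ and $2$, and let $b=\int_{B_2}dV_{u'}$. Take a cutoff $0\le\kappa\le1$, equal to $1$ on $B_1$ and supported in $B_2$, with $|\Delta'\kappa|\le C$ [CC]. Solve
$$dV_{u''}=c_0\big(1+b^{-1/(4n)}\kappa\big)\,dV_{u'},\qquad\inf(\varphi-u'')=0,$$
where necessarily $\frac12\le c_0\le1$. By the Cauchy–Schwarz inequality, $\|dV_{u''}/d\mu\|_{2n}\le C$. Lemma 8.1(b) and (8.1) then give $\int e^{|u''-u'|}dV_{u'}\le C$. By Jensen's inequality, $\int_{B_2}|u''-u'|\,dV_{u'}\le b\log(C/b)$.

The function $n+\Delta'(u''-u')$ is positive. By the arithmetic–geometric mean inequality, it is at least $c\,b^{-1/(4n^2)}$ on $B_1$. Integrating it against $\kappa$ and using volume doubling gives
$$b^{-1/(4n^2)}\le C\big(1+\log(C/b)\big).$$
Thus $b\ge c$ for every center, and the diameter of $\omega'$ is bounded.

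Regard $\Omega$ as a metric on $-K_X$, and apply [LS] with the metric $e^{-u'}\Omega$. The function $u_{FS}=\frac1k\log\sum|s_\alpha|^2_\Omega$ satisfies $|u_{FS}-u'|\le C$. By (8.1), $y=e^{k(u_{FS}-\varphi)}$ satisfies
$$y\le C,\qquad\|y^{-1/k}\|_t\le C.$$

It remains to bound $y$ below, and crude estimates suffice for this. By (1.4) and (5.7), $|\chi|+|\varphi|\le Ct$. The maximum principle for $\log\operatorname{tr}_g\hat g+A\chi$ then gives $e^{-Ct}\hat g\le g\le e^{Ct}\hat g$. Tracing (1.7) with $\hat g$ writes $\hat\Delta\varphi$ as a function plus the divergence of a vector field, both of size at most $e^{Ct}$. So $\|\varphi\|_{C^{1/2}(\hat g)}\le e^{Ct}$. With Cauchy's estimates for the $s_\alpha$, this gives $\|y\|_{C^{1/2}(\hat g)}\le e^{Ct}$.

If $y_0=\min y\le1$, then $y\le2y_0$ on a set of $\mu$-measure at least $y_0^{4n}e^{-Ct}$. Therefore
$$(2y_0)^{-t/k}\,y_0^{4n}\,e^{-Ct}\le C^t.$$
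For $t\ge8nk$ this gives $y_0\ge c$. ∎

Now let $t_i\to\infty$. After passing to a subsequence, the images $X_i$ of these embeddings converge to a normal variety $Y$. The convergence is smooth near compact subsets of $Y_{\rm reg}$, and we identify such subsets with subsets of $X_i$.

**Smooth convergence.** For $|t-t_i|\le4$, the function $w=\varphi(t)-u_{FS}$ is bounded and satisfies $\Box w\ge\operatorname{tr}_g\omega_{FS}-C$. The bisectional curvature of $\omega_{FS}|_{X_i}$ is bounded above by that of projective space. So Lemma 1.1(a) gives $\omega_{FS}\le C\omega$ for $|t-t_i|\le3$.

By (5.7), $dV$ is uniformly comparable to $\Omega_{FS}=e^{-u_{FS}}\Omega$. The function $U=\log(\Omega_{FS}/\omega_{FS}^n)$ therefore satisfies
$$U\ge-C,\qquad\int e^U\omega_{FS}^n\le C,\qquad i\partial\bar\partial U=\mathrm{Ric}(\omega_{FS}|_{X_i})-\omega_{FS}.$$
By the mean value inequality, $U$ is uniformly bounded near compact subsets of $Y_{\rm reg}$. This has two consequences.

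First, the isomorphisms $\mathcal O(1)|_{X_i}\cong-kK_{X_i}$ subconverge to an isomorphism on $Y_{\rm reg}$. The limiting volume form $\Omega_{FS}$ has finite mass, so $Y$ is log terminal (cf. [DoS]). Thus $Y$ is $\mathbb Q$-Fano.

Second, $\omega$ is locally uniformly equivalent to $\omega_{FS}$. By Lemma 1.1(b), $\omega(t_i+s)$ subconverges smoothly on $Y_{\rm reg}\times[-2,2]$ to a flow $\omega_\infty(s)$. Since $\gamma\to0$, we have $\omega_\infty=\omega_{FS}+i\partial\bar\partial w_\infty$ with $w_\infty$ bounded.

**The soliton equation.** The functions $f$ are uniformly Lipschitz in space and time, so they subconverge to some $f_\infty$. By (1.8),
$$\mathrm{Ric}(\omega_\infty)+i\partial\bar\partial f_\infty=\omega_\infty.$$
By Lemma 6.1 and (2.4), the forms $a=\tau+\partial p$ associated to $\nu^j$ satisfy $a-\partial f\to0$ and $\nabla a\to0$ in $L^2(X\times[j,j+1])$. Hence $\nabla\partial f_\infty=0$, and $\omega_\infty(s)$ is a soliton.

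Holomorphic vector fields on $Y_{\rm reg}$ extend to $Y$ by normality. So $\omega_\infty(s)$ moves by a continuous family of automorphisms of $Y$. In particular, its length metric $d_s$ on $Y_{\rm reg}$ depends continuously on $s$.

**Gromov–Hausdorff convergence.** Since $w_\infty$ is bounded, $\int_{Y_{\rm reg}}\omega_\infty^n=V$. So the complement in $X_i$ of a large compact subset of $Y_{\rm reg}$ has small volume. By the lower volume bound for balls, for each $\eta>0$ some compact subset of $Y_{\rm reg}$ is $\eta$-dense in $(X,g(t_i))$ for all large $i$.

It remains to prove $d_{g(t_i)}(x,y)\to d_0(x,y)$ for $x,y\in Y_{\rm reg}$. Smooth convergence gives $\limsup d_{g(t_i)}(x,y)\le d_0(x,y)$.

For the reverse inequality, fix a small $s>0$ and let $h=\min\{d_{-s}(x,\cdot),d_{-s}(x,y)\}$. Let $\psi\le0$ be an $\omega_{FS}$-plurisubharmonic function with logarithmic poles exactly along $Y_{\rm sing}$. Since $\omega_\infty$ has bounded potentials, integration by parts bounds the Dirichlet energy of $\max(\psi,-2l)$ by $Cl$. So the cutoffs $\kappa_l=\min\{1,(2+\psi/l)_+\}$ have compact support in $Y_{\rm reg}$, exhaust it, and have Dirichlet energy $O(1/l)$.

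Transplant $\kappa_lh$ to a function $h_{i,l}$ on $(X,g(t_i-s))$, extended by zero. Then
$$\lim_{l\to\infty}\limsup_{i\to\infty}\int\big(|dh_{i,l}|^2-1-s\big)_+\,d\mu=0.$$
By Lemma 2.1(a),(b), the function $P_{t_i-s,t_i}h_{i,l}$ is $(1+s)$-Lipschitz when $l$, and then $i$, are large.

Near $x$ and $y$ the metrics are uniformly equivalent to the Euclidean one, and the $h_{i,l}$ are uniformly Lipschitz. They are also uniformly bounded on $X$. A local barrier therefore shows that the heat flow changes their values at $x$ and $y$ by $O(\sqrt s)$, uniformly in $i$ and $l$. Thus
$$\liminf_{i\to\infty}d_{g(t_i)}(x,y)\ge\frac{d_{-s}(x,y)-C_{x,y}\sqrt s}{1+s}.$$
Letting $s\to0$ completes the proof of Theorem C. ∎
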